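\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\SA}{\mathcal{SA}}
\newcommand{\HA}{\mathcal{HA}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Invisible spectrum in the Schur--Agler class]{Schur--Agler and
Herglotz--Agler classes of functions: invisible spectrum and the failure of
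inverse-closedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Schur--Agler and Herglotz--Agler classes are defined by evaluating a
function at commuting tuples of operators. We show that, in four or more
variables, the point values of an operator-valued function do not even control
whether these evaluations are uniformly invertible. We construct a Schur--Agler
function, continuous on the closed polydisk and with compact values of
arbitrarily small norm, which is quasinilpotent in $H^\infty$ but whose spectrum
in the algebra of functions of finite Agler norm is the closed unit disk. Thus
this algebra is not inverse-closed in $H^\infty$, and only entire functions
operate on it. It also follows that a Herglotz--Agler function can be uniformly
close to the identity and still leave the class when any positive constant is
subtracted. The same construction gives four commuting contractions which satisfy
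von Neumann's inequality but are not jointly similar to any tuple having a
commuting unitary dilation.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cU$ be a separable Hilbert space, and let
$F(\zeta)=\sum_\alpha F_\alpha\zeta^\alpha$ be a holomorphic function on the
polydisk $\D^d$ with values in the algebra $\cL(\cU)$ of bounded operators on
$\cU$. For a commuting tuple $T=(T_1,\dots,T_d)$ of strict contractions on a
separable Hilbert space, put $F(T)=\sum_\alpha F_\alpha\otimes T^\alpha$. Two
norms are attached to $F$:
$$
\|F\|_\infty=\sup_{\zeta\in\D^d}\|F(\zeta)\|,\qquad
\|F\|_{\cA}=\s_T\|F(T)\|.
$$
The functions for which they are finite form Banach algebras
$H^\infty(\D^d,\cL(\cU))$ and $\cA_d(\cU)$, respectively. We call $\|F\|_\cA$ the
\emph{Agler norm}. The closed unit ball of $\cA_d(\cU)$ is the Schur--Agler class
$\SA(\D^d,\cL(\cU))$. The Herglotz--Agler class $\HA(\D^d,\cL(\cU))$ is defined by
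the condition $\re F(T)\ge0$ for all such $T$. The following theorem of Agler
\cite{Ag} is the reason for the interest in these classes.

\begin{theorem}\label{T:Agler}
For a function $S\colon\D^d\to\cL(\cU)$ the following are equivalent.
\begin{enumerate}
\item $S\in\SA(\D^d,\cL(\cU))$.
\item There are positive kernels $K_1,\dots,K_d$ such that
$$
I-S(\omega)^*S(\zeta)=\sum_{j=1}^d(1-\overline\omega_j\zeta_j)K_j(\omega,\zeta).
$$
\item $S$ is the transfer function of a Givone--Roesser system with unitary
colligation matrix.
\end{enumerate}
\end{theorem}

Ball and Kaliuzhnyi-Verbovetskyi \cite{BK} proved the corresponding theorems for
the Herglotz--Agler class and for both classes over the right polyhalfplane. In
particular, they identified the Herglotz--Agler functions over the polyhalfplane
with the Schur complements of certain operator pencils (long-resolvent
realizations). Invertibility in $\cA_d(\cU)$ has a similar description, the
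Toeplitz corona theorem \cite{BT,AM}.

\begin{theorem}\label{T:Toeplitz}
For $F\in H^\infty(\D^d,\cL(\cU))$ and $\delta>0$ the following are equivalent.
\begin{enumerate}
\item $GF=I$ for some $G$ with $\|G\|_\cA\le1/\delta$.
\item There are positive kernels $K_1,\dots,K_d$ such that
\begin{equation}\label{E:TC}
F(\omega)^*F(\zeta)-\delta^2I
=\sum_{j=1}^d(1-\overline\omega_j\zeta_j)K_j(\omega,\zeta).
\end{equation}
\end{enumerate}
\end{theorem}

None of these criteria is a pointwise condition, and one would like to know how
much the point values of a function say about them. For $d\le2$ the two norms
coincide, by And\^o's theorem \cite{An}. For $d\ge3$ they differ \cite{Pa,Va}.
Whether they are equivalent is a long-standing question; see Hartz \cite{H}, who
bounds their ratio on scalar polynomials by a power of the logarithm of the
degree, and Hartz and Wang \cite{HW}. Realization theory, however, rests on
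inverses, Cayley transforms and Schur complements, and for these much less than
equivalence of norms would be enough. We consider three questions.
\begin{enumerate}
\item \emph{Invertibility.} If $F\in\cA_d(\cU)$ and $\|I-F\|_\infty<1$, does
$F^{-1}$ belong to $\cA_d(\cU)$?
\item \emph{Strict passivity.} If $f$ is a Herglotz--Agler function whose values
have real part at least $\frac12I$, is $f-cI$ a Herglotz--Agler function for some
$c>0$?
\item \emph{Similarity.} If a commuting tuple satisfies von Neumann's inequality
for scalar polynomials, is it jointly similar to a tuple with a commuting unitary
dilation?
\end{enumerate}
For $d\le2$ all three answers are affirmative. We prove that for $d\ge4$ all three
are negative. The first two are settled by a single function.

\begin{theorem}\label{T:intro}
Let $d\ge4$ and $\varepsilon>0$. There is a function $S\in\SA(\D^d,\cL(\cU))$,
continuous on $\overline\D{}^d$ and with compact values, such that
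$$
\|S^n\|_\infty\le(\varepsilon/n)^n\quad\text{and}\quad\|S^n\|_\cA=1
\qquad\text{for all }n\ge1.
$$
The spectrum of $S$ is $\{0\}$ in $H^\infty(\D^d,\cL(\cU))$ and is $\overline\D$
in $\cA_d(\cU)$.
\end{theorem}

This is an instance of what Nikolski \cite{Ni} calls invisible spectrum, first
found by Wiener and Pitt \cite{WP} in the algebra of measures. For the failure of
the corona theorem in a multiplier algebra of a complete Pick space see
\cite{AHMR}. The phenomenon is different from Treil's counterexample to the
operator corona problem \cite{Tr}, in which a one-sided inverse is unbounded: here
$(I-S)^{-1}$ is a two-sided inverse and is uniformly close to $I$.

Theorem \ref{T:intro} implies that the two norms are not equivalent, but it does
not follow from this. The algebra $C^1$, for instance, is inverse-closed in $C$.
Nor could the theorem be proved with tuples of Foguel--Hankel type, such as those
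studied in \cite{H}. If $T$ is $2\times2$ block triangular and its diagonal blocks
have commuting unitary dilations, then
$$
\|F(T)^n\|\le\|F\|_\infty^n+n\|F\|_\infty^{n-1}\|F(T)\|,
$$
so the spectral radius of $F(T)$ is at most $\|F\|_\infty$. What is needed is a new
gain at every multiplication. Tensor powers of Parrott's example \cite{Pa} have
such a gain, but they use new variables for each factor. Our task is to keep the
number of variables fixed.

As for the third question, Parrott's triple satisfies von Neumann's inequality and
has no dilation, but it is similar to a triple which has one. Paulsen \cite{Pau}
showed that the completely bounded norms of contractive homomorphisms on algebras
of holomorphic functions can grow with the dimension of the domain. Pisier
\cite{Pi} found a polynomially bounded operator which is not similar to a
contraction. Theorem \ref{T:similar} below gives a contractive homomorphism of the
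algebra of the fixed polydisk $\D^4$ which is not completely bounded.

Our tuples are weighted shifts on finite subsets of $\Z^4$. As in Parrott's
example, the weights are unitary and have nontrivial holonomy. (Scalar weighted
shifts on all of $\Z_+^d$ with nonzero weights always dilate \cite{H17}.) The
subsets come from a partially ordered set of arbitrary height, in which every
element branches widely upwards and downwards, every interval is a chain, and
which nevertheless embeds in $\Z^4$. In height one it is the point--rectangle
configuration used by Chazelle \cite{Ch} in range searching; see also
\cite{BCSTT}. The new step is to index the digits of that configuration by the
nodes of a tree. We use four variables and matrices of unbounded size in an
essential way. We do not settle the case $d=3$, or the first two questions for
scalar-valued functions.

Section \ref{S:prelim} collects preliminary facts. Section \ref{S:shifts} contains
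the construction. Section \ref{S:SA} treats the Schur--Agler class and proves
Theorem \ref{T:intro}, and Section \ref{S:HA} treats the Herglotz--Agler class.
These sections are elementary. Section \ref{S:vN} answers the third question,
using a theorem of Haagerup and Thorbj{\o}rnsen.

We write $\Pi$ for the open right halfplane. For $w\in\Pi^d$, the symbol
$\frac{w-1}{w+1}$ denotes the point of $\D^d$ with coordinates
$\frac{w_j-1}{w_j+1}$. The same formula maps commuting tuples of bounded strictly
accretive operators bijectively onto commuting tuples of strict contractions. Hence
the Herglotz--Agler class $\HA(\Pi^d,\cL(\cU))$ of \cite{BK} consists of the
functions $F(\frac{w-1}{w+1})$ with $F\in\HA(\D^d,\cL(\cU))$.

\section{Preliminaries}\label{S:prelim}

\subsection{Evaluation at commuting tuples}\label{S:eval}

The map $F\mapsto F(T)$ is multiplicative and respects bounded direct sums of
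functions. Suppose that $T$ consists of commuting contractions, not necessarily
strict, and that $F$ is a polynomial or $T$ is nilpotent. Then $F(T)$ is a finite
sum and equals $\lim_{s\uparrow1}F(sT)$. Therefore $\|F(T)\|\le\|F\|_\cA$, and
$\re F(T)\ge0$ if $F$ is a Herglotz--Agler function.

A function of four variables can be viewed as a function of $d>4$ variables, and a
commuting quadruple can be completed by zeros. So it is enough to give each
construction for $d=4$.

\subsection{Nilpotent contractions}

Let $J_k$ be the shift on a Hilbert space with orthonormal basis
$\xi_0,\dots,\xi_k$, that is, $J_k\xi_l=\xi_{l+1}$ for $l<k$ and $J_k\xi_k=0$. The
next statement combines von Neumann's inequality with the classical theorems of
Schur and of Carath\'eodory and Toeplitz; see e.g.\ \cite{FF}.

\begin{proposition}\label{P:classical}
For a formal power series $\varphi(z)=\sum_n\varphi_nz^n$ the following are
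equivalent.
\begin{enumerate}
\item $\varphi$ is the Taylor series of a holomorphic function on $\D$ with
$|\varphi|\le1$.
\item $\|\varphi(N)\|\le1$ for every nilpotent contraction $N$.
\item $\|\varphi(J_k)\|\le1$ for every $k$.
\end{enumerate}
The same is true if each of the three inequalities is replaced by nonnegativity of
the real part.
\end{proposition}

\subsection{Representations of free groups}\label{S:free}

This subsection is used only in Section \ref{S:vN}. Let $G$ be a free group on
finitely many generators (at least two), and let $\lambda$ be its left regular
representation. For a reduced word $h$, let $P_h$ be the projection of $\ell^2(G)$
onto the span of the reduced words which begin with $h$. For a generator $g$ we
have
$$
\lambda(g)=C_g+A_g,\qquad\text{where }C_g=P_g\lambda(g),\quad
A_g=\lambda(g)P_{g^{-1}}.
$$
A \emph{positive word} is a product $h=g_i\cdots g_1$ of generators. For such a
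word put $C_h=C_{g_i}\cdots C_{g_1}$ and $A_h=A_{g_i}\cdots A_{g_1}$; for the empty
word both are $I$. These are contractions with $C_h=P_hC_h$ and
$A_h=A_hP_{h^{-1}}$. Consequently
\begin{equation}\label{E:rowcol}
\sum_{|h|=i}C_hC_h^*\le I,\qquad\sum_{|h|=i}A_h^*A_h\le I,
\end{equation}
where the sums run over the positive words of length $i$. Since $A_gC_{g'}=0$ for
any two generators, expanding the product gives
\begin{equation}\label{E:split}
\lambda(h)=\sum_{h=h'h''}C_{h'}A_{h''},
\end{equation}
where $h'$ and $h''$ are positive words. This decomposition underlies Haagerup's
inequality \cite{Ha} and its version with operator coefficients \cite{Bu}.

Haagerup and Thorbj{\o}rnsen \cite[Theorem B]{HT} proved that there are
finite-dimensional unitary representations $\pi_1,\pi_2,\dots$ of $G$ such that
$\|\pi_M(x)\|\to\|\lambda(x)\|$ for every $x$ in the group algebra $\C[G]$. We need
the following consequence.

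\begin{proposition}\label{P:HT}
Let $H\subset G$ be finite and let $N\ge1$. There is a finite-dimensional unitary
representation $\pi$ of $G$ such that
$$
\Big\|\sum_{h\in H}a_h\otimes\pi(h)\Big\|
\le\Big\|\sum_{h\in H}a_h\otimes\lambda(h)\Big\|+1
$$
for all contractions $a_h$ on any Hilbert space of dimension at most $N$.
\end{proposition}

\begin{proof}
The representations $\pi_M$ define a $*$-homomorphism from the reduced
$C^*$-algebra of $G$ into the algebra of bounded sequences of matrices modulo null
sequences. A $*$-homomorphism is completely contractive, so
$$
\limsup_M\Big\|\sum a_h\otimes\pi_M(h)\Big\|\le\Big\|\sum a_h\otimes\lambda(h)\Big\|
$$
for each family $(a_h)$ of $N\times N$ contractions. These families form a compact
set, on which all the norms in question are Lipschitz functions with a common
constant. Hence $\pi=\pi_M$ works for large $M$. Smaller matrices are padded with
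zeros.
\end{proof}

\section{Weighted shifts associated with a tree}\label{S:shifts}

Throughout this section $k\ge1$ and $r\ge2$ are fixed integers, and $m=r^2$.

\subsection{Cells}

Let $\cT$ be the set of words of length at most $k$ in the letters $1,\dots,r$. It
is a tree whose root is the empty word, and the children of $\nu$ are
$\nu1,\dots,\nu r$. Let $\cT^\circ$ be the set of nonempty words. For $\nu\in\cT$,
let $[\nu]\subset\cT^\circ$ be the set of nonempty initial segments of $\nu$,
including $\nu$ itself if it is nonempty. Put
$$
\Omega=\{0,1,\dots,m-1\}^{\cT^\circ}.
$$

\begin{definition}
A \emph{cell of type $\nu$} is a subset of $\Omega$ obtained by fixing all
coordinates outside $[\nu]$ and leaving those in $[\nu]$ free. The \emph{level}
$|v|$ of a cell $v$ is the length of its type. We denote by $\cP$ the set of all
cells, ordered by inclusion, and by $\cP_l$ the set of cells of level $l$. We write
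$u\lessdot v$ if $u\subset v$ and $|v|=|u|+1$.
\end{definition}

\begin{proposition}\label{P:cells}
The cells have the following properties.
\begin{enumerate}
\item If $|u|<k$, there are exactly $r$ cells $v$ with $u\lessdot v$. If $|v|>0$,
there are exactly $m$ cells $u$ with $u\lessdot v$. Hence
$r|\cP_l|=m|\cP_{l+1}|$ for $l<k$.
\item If $u\subset v$, there is exactly one chain
$u=v_0\lessdot v_1\lessdot\dots\lessdot v_i=v$.
\item A nonempty intersection of cells is a cell.
\end{enumerate}
\end{proposition}

\begin{proof}
A cell of type $\mu$ can be contained in a cell of type $\nu$ only if
$[\mu]\subset[\nu]$, that is, only if $\mu$ is an initial segment of $\nu$. In that
case each cell of type $\mu$ lies in exactly one cell of type $\nu$, and each cell
of type $\nu$ is the disjoint union of $m^{|\nu|-|\mu|}$ cells of type $\mu$. This
gives (1) and (2). If cells of types $\mu$ and $\nu$ share a point $\omega$, their
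intersection consists of the points which agree with $\omega$ outside
$[\mu]\cap[\nu]$. Since $[\mu]\cap[\nu]=[\kappa]$, where $\kappa$ is the longest
common initial segment, we get (3).
\end{proof}

\subsection{An embedding in $\Z^4$}

We order $\Z^4$ coordinatewise.

\begin{proposition}\label{P:embed}
There is a map $\beta\colon\cP\to\Z^4$ such that $u\subset v$ if and only if
$\beta(u)\le\beta(v)$.
\end{proposition}

\begin{proof}
List $\cT^\circ$ lexicographically in two ways, using first the alphabet order
$1<\dots<r$ and then the reverse one. In both lists a word precedes its
extensions. Let $p_1(\mu)$ and $p_2(\mu)$ be the positions of $\mu$ in the two
lists, counted from $1$, and give the empty word position $0$ in both. Two words,
neither of which extends the other, appear in opposite orders in the two lists.
Therefore
\begin{equation}\label{E:path}
[\nu]=\{\mu\in\cT^\circ\colon p_1(\mu)\le p_1(\nu)\text{ and }p_2(\mu)\le p_2(\nu)\}.
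\end{equation}
For $\omega\in\Omega$ and $i=1,2$ define the integer
$$
x_i(\omega)=\sum_{\mu\in\cT^\circ}\omega_\mu\,m^{p_i(\mu)-1}.
$$
Let $v$ be a cell of type $\nu$. By \eqref{E:path}, the numbers $x_i(\omega)$ with
$\omega\in v$ differ only in their $p_i(\nu)$ lowest base-$m$ digits. So they lie
in a single $m$-adic interval $I_i(v)$ of $m^{p_i(\nu)}$ consecutive integers. Put
$R(v)=I_1(v)\times I_2(v)$.

The point $(x_1(\omega),x_2(\omega))$ lies in $R(v)$ exactly when $\omega$ has the
values prescribed by $v$ at every $\mu$ such that $p_1(\mu)>p_1(\nu)$ or
$p_2(\mu)>p_2(\nu)$. By \eqref{E:path} this means that $\omega\in v$. Hence
$R(u)\subset R(v)$ implies $u\subset v$. Conversely, if $u\subset v$, then $I_i(u)$
and $I_i(v)$ are $m$-adic intervals which meet, and the first is not longer than
the second. So $R(u)\subset R(v)$.

Finally, if $R(v)=[a_1,b_1]\times[a_2,b_2]$, put $\beta(v)=(-a_1,b_1,-a_2,b_2)$.
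Inclusion of rectangles then becomes the order of $\Z^4$.
\end{proof}

Consider the finite set
$$
X=\{\gamma\in\Z^4\colon\beta(u)\le\gamma\le\beta(v)\text{ for some }u,v\in\cP\}.
$$
It is \emph{order convex}: any point of $\Z^4$ lying between two points of $X$
belongs to $X$. For $\gamma\in X$ put
$$
c(\gamma)=\bigcap\{v\in\cP\colon\gamma\le\beta(v)\}.
$$
This intersection contains every cell $u$ with $\beta(u)\le\gamma$. So it is
nonempty, and it is a cell by Proposition \ref{P:cells}(3). From the definition and
Proposition \ref{P:embed} we obtain
\begin{equation}\label{E:c}
c(\beta(v))=v,\qquad\text{and}\qquad
c(\gamma)\subset c(\gamma')\ \text{ whenever }\gamma\le\gamma'.
\end{equation}

\subsection{The tuple and the polynomial}

Let $\cE=\C^M$. A \emph{system of weights} is a choice of a unitary matrix
$W_{vu}$ on $\cE$ for every pair $u\lessdot v$. No compatibility is required. For
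$u\subset v$ we define $W_{vu}=W_{v_iv_{i-1}}\cdots W_{v_1v_0}$, using the chain
from Proposition \ref{P:cells}(2); in particular $W_{vv}=I$. Because the chain is
unique,
\begin{equation}\label{E:cocycle}
W_{wv}W_{vu}=W_{wu}\qquad\text{for }u\subset v\subset w.
\end{equation}

Let $(\delta_\gamma)$ and $(e_v)$ be the standard bases of $\ell^2(X)$ and
$\ell^2(\cP)$, and let $E_{vu}$ be the matrix units on $\ell^2(\cP)$. Fix
$0<t\le1$. For $\alpha\in\Z_+^4$ define an operator $T(\alpha)$ on
$\ell^2(X)\otimes\cE$ by
\begin{equation}\label{E:T}
T(\alpha)(\delta_\gamma\otimes\eta)=
t^{|c(\gamma+\alpha)|-|c(\gamma)|}\,
\delta_{\gamma+\alpha}\otimes W_{c(\gamma+\alpha)c(\gamma)}\eta
\end{equation}
if $\gamma+\alpha\in X$, and by $T(\alpha)(\delta_\gamma\otimes\eta)=0$ otherwise.
Let $T_1,\dots,T_4$ be the operators obtained when $\alpha$ is a unit vector.
Define also a matrix polynomial with values in $\cL(\ell^2(\cP)\otimes\cE)$ by
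\begin{equation}\label{E:S}
S(\zeta)=\frac1{\sqrt{rm}}\sum_{u\lessdot v}
\zeta^{\beta(v)-\beta(u)}\,E_{vu}\otimes\overline{W_{vu}},
\end{equation}
where the bar denotes entrywise complex conjugation.

\begin{theorem}\label{T:block}
For every system of weights and every $0<t\le1$ the following hold.
\begin{enumerate}
\item $T=(T_1,\dots,T_4)$ is a nilpotent tuple of commuting contractions, and
$T^\alpha=T(\alpha)$.
\item $S^{k+1}=0$ and $\|S\|_\cA\le1$.
\item $\|S\|_\infty=(rm)^{-1/2}\big\|\sum_{u\lessdot v}E_{vu}\otimes W_{vu}\big\|$.
\item There are orthonormal vectors $\xi_0,\dots,\xi_k$ whose span is invariant
under $S(T)$, and on this span $S(T)=tJ_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{(1)} The operator $T(\alpha)$ maps distinct summands
$\delta_\gamma\otimes\cE$ contractively into distinct summands, so it is a
contraction. If $\gamma$ and $\gamma+\alpha+\alpha'$ lie in $X$, then so does
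$\gamma+\alpha$, by order convexity. Together with \eqref{E:c} and
\eqref{E:cocycle}, this gives $T(\alpha')T(\alpha)=T(\alpha+\alpha')$. Nilpotence
holds because $X$ is finite.

\textbf{(2)} The values of $S$ raise the level by one, so $S^{k+1}=0$. Let $T'$ be
any commuting quadruple of contractions. As a block matrix indexed by $\cP$, the
operator $S(T')$ has entries of norm at most $(rm)^{-1/2}$, and its $(v,u)$ entry
vanishes unless $u\lessdot v$. For a vector $x=(x_u)$, the Cauchy--Schwarz
inequality and Proposition \ref{P:cells}(1) give
$$
\|S(T')x\|^2\le\frac1{rm}\sum_v\Big(\sum_{u\lessdot v}\|x_u\|\Big)^2
\le\frac1r\sum_v\sum_{u\lessdot v}\|x_u\|^2\le\|x\|^2.
$$

\textbf{(3)} For $\zeta\in\T^4$, the matrix $S(\zeta)$ is conjugate to $S(1,1,1,1)$
by the diagonal unitary $\sum_v\zeta^{\beta(v)}E_{vv}\otimes I$. Now use the
maximum principle and the fact that complex conjugation preserves the norm of a
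matrix.

\textbf{(4)} Let $\psi=M^{-1/2}\sum_j\eta_j\otimes\eta_j$, where $(\eta_j)$ is the
standard basis of $\cE$. Then $(\overline W\otimes W)\psi=\psi$ for every unitary
$W$. After reordering the tensor factors, put
\begin{equation}\label{E:xi}
\xi_l=|\cP_l|^{-1/2}\sum_{v\in\cP_l}e_v\otimes\delta_{\beta(v)}\otimes\psi,
\qquad l=0,\dots,k.
\end{equation}
By \eqref{E:c} and \eqref{E:T}, the summand of $S(T)$ indexed by $u\lessdot v$
sends $e_u\otimes\delta_{\beta(u)}\otimes\psi$ to
$t(rm)^{-1/2}e_v\otimes\delta_{\beta(v)}\otimes\psi$. It annihilates all other terms
of \eqref{E:xi}. Each $v\in\cP_{l+1}$ arises from $m$ cells $u$, so for $l<k$
$$
S(T)\xi_l=\frac{tm}{\sqrt{rm}}\Big(\frac{|\cP_{l+1}|}{|\cP_l|}\Big)^{1/2}\xi_{l+1}
=t\,\xi_{l+1}.
$$
Clearly $S(T)\xi_k=0$.
\end{proof}

Thus the weights cancel when $S$ is evaluated at $T$, while they remain present in
the point values of $S$. It remains to choose them so that the norm in (3) is
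small.

\section{The Schur--Agler class over the polydisk}\label{S:SA}

We begin with an explicit system of scalar weights.

\begin{proposition}\label{P:scalar}
For all $k$ and $r$ there is a system of weights with $\cE=\C$ for which
$\|S\|_\infty\le\sqrt{2/r}$.
\end{proposition}

\begin{proof}
Let $u\lessdot v$, where $u$ has type $\nu$ and $v$ has type $\nu j$. The children
$\nu1,\dots,\nu r$ are not in $[\nu]$, so the corresponding coordinates have fixed
values $a_1,\dots,a_r$ on $u$. Put
$$
W_{vu}=\exp\Big(\frac{2\pi\sqrt{-1}}m\,a_j(a_1+\dots+a_{j-1})\Big).
$$
For each cell $v$ of positive level let
$h_v=m^{-1/2}\sum_{u\lessdot v}W_{vu}e_u$. This is a unit vector, and cells of the
same type give vectors with disjoint supports. With $S_1=S(1,1,1,1)$ we have
$S_1^*S_1=\frac1r\sum_vh_vh_v^*$. This operator is block diagonal with respect to
the types. Its block for a type $\nu$ with $|\nu|<k$ is
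$\frac1r(Q_1+\dots+Q_r)$, where $Q_j$ is the orthogonal projection onto the span of
the vectors $h_v$ with $v$ of type $\nu j$. The remaining blocks vanish.

Let $i<j$. The norm of $Q_iQ_j$ equals that of the matrix
$[\langle h_v,h_{v'}\rangle]$, where $v$ has type $\nu i$ and $v'$ has type $\nu j$.
An entry is zero unless $v$ and $v'$ agree at all coordinates outside
$[\nu]\cup\{\nu i,\nu j\}$. Fixing those coordinates leaves an $m\times m$ block, in
which $v$ is indexed by $a_j$ and $v'$ by $a_i$. The cells $v$ and $v'$ contain
exactly one common cell $u$ of type $\nu$, and
$$
\langle h_v,h_{v'}\rangle=\frac1mW_{vu}\overline{W_{v'u}}
=\frac1m\,\theta(a_i)\,\theta'(a_j)\exp\Big(-\frac{2\pi\sqrt{-1}}m\,a_ia_j\Big)
$$
with unimodular functions $\theta,\theta'$. The block is therefore $m^{-1/2}$ times
a unitary matrix, and $\|Q_iQ_j\|=1/r$. It follows that
$$
\|Q_1+\dots+Q_r\|=\big\|[Q_iQ_j]_{i,j=1}^r\big\|\le1+\frac{r-1}r<2.
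$$
Hence $\|S\|_\infty^2=\|S_1\|^2\le2/r$.
\end{proof}

The following theorem is the main result of the paper.

\begin{theorem}\label{T:main}
Let $d\ge4$ and $\varepsilon>0$. There are a separable Hilbert space $\cU$ and a
function $S\colon\overline\D{}^d\to\cL(\cU)$, which is a uniform limit of
polynomials with finite-rank coefficients, such that
\begin{equation}\label{E:quasinil}
\|S^n\|_\infty\le(\varepsilon/n)^n\qquad(n\ge1)
\end{equation}
and the following holds. For every power series $\varphi(z)=\sum_n\varphi_nz^n$ with
positive radius of convergence, the series $\varphi(S)=\sum_n\varphi_nS^n$ converges
uniformly on $\overline\D{}^d$, and these conditions are equivalent:
\begin{enumerate}
\item $\varphi(S)\in\SA(\D^d,\cL(\cU))$.
\item $\varphi$ converges on $\D$ and $|\varphi|\le1$ there.
\end{enumerate}
Consequently $\|\varphi(S)\|_\cA=\|\varphi\|_{H^\infty(\D)}$, where the right side
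is $+\infty$ if $\varphi\notin H^\infty(\D)$.
\end{theorem}

\begin{proof}
For each $k\ge1$ choose $r\ge\max(2,2k^2/\varepsilon^2)$, take the weights of
Proposition \ref{P:scalar}, and set $t=1$. Denote the resulting polynomial, its
finite-dimensional coefficient space and the tuple by $S^{(k)}$, $\cU_k$ and
$T^{(k)}$. Put
$$
\cU=\bigoplus_{k\ge1}\cU_k,\qquad S=\bigoplus_{k\ge1}S^{(k)}.
$$
Since $\|S^{(k)}\|_\infty\le\varepsilon/k$, the partial sums converge uniformly.
The $n$-th power of $S^{(k)}$ vanishes for $k<n$, which gives \eqref{E:quasinil}.
Hence the series $\varphi(S)$ converges uniformly. It is the direct sum of the
polynomials $\varphi(S^{(k)})$.

(2)$\Rightarrow$(1): Let $T$ be a commuting tuple of strict contractions. By Theorem
\ref{T:block}(2), each $S^{(k)}(T)$ is a nilpotent contraction. So
$\|\varphi(S^{(k)}(T))\|\le1$ by Proposition \ref{P:classical}, and the direct sum
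$\varphi(S)(T)$ of these operators is a contraction.

(1)$\Rightarrow$(2): Each summand $\varphi(S^{(k)})$ is a polynomial in the
Schur--Agler class. By Section \ref{S:eval}, $\|\varphi(S^{(k)}(T^{(k)}))\|\le1$.
Restricting to the invariant subspace in Theorem \ref{T:block}(4), we get
$\|\varphi(J_k)\|\le1$ for every $k$. Proposition \ref{P:classical} now gives (2).

The last assertion follows by applying the equivalence to scalar multiples of
$\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:intro}]
Taking $\varphi(z)=z^n$ gives $\|S^n\|_\cA=1$. By \eqref{E:quasinil}, $S$ is
quasinilpotent in $H^\infty(\D^d,\cL(\cU))$. For $\lambda\ne0$, the only possible
inverse of $\lambda I-S$ is the pointwise inverse. This is $\varphi(S)$ with
$\varphi(z)=1/(\lambda-z)$, and it belongs to $\cA_d(\cU)$ exactly when
$|\lambda|>1$. Since the spectrum is closed, it equals $\overline\D$.
\end{proof}

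The first question of the Introduction is answered as follows.

\begin{corollary}\label{C:corona}
Let $d\ge4$ and $0<\varepsilon<1$. There is a function $F\in\cA_d(\cU)$ with
$\|I-F\|_\infty\le\varepsilon$ which has neither a left nor a right inverse in
$\cA_d(\cU)$. For this $F$, a decomposition \eqref{E:TC} does not exist for any
$\delta>0$.
\end{corollary}

\begin{proof}
Take $F=I-S$. Its values are invertible, so any one-sided inverse equals
$(I-S)^{-1}$, which is not in $\cA_d(\cU)$. The last statement follows from Theorem
\ref{T:Toeplitz}.
\end{proof}

The function $1/(1-z)$ plays no special role here.

\begin{corollary}\label{C:operate}
Let $d\ge4$ and $\varepsilon>0$, and let $\varphi$ be holomorphic on a disk with
center $0$ and radius greater than $\varepsilon$. The following are equivalent.
\begin{enumerate}
\item $\varphi(F)\in\cA_d(\cU)$ for every separable $\cU$ and every
$F\in\cA_d(\cU)$ with $\|F\|_\infty\le\varepsilon$.
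\item $\varphi$ extends to an entire function.
\end{enumerate}
\end{corollary}

\begin{proof}
(2)$\Rightarrow$(1) holds in any Banach algebra.

(1)$\Rightarrow$(2): Given $R>0$, take $S$ from Theorem \ref{T:main} with
$\varepsilon/R$ in place of $\varepsilon$, and apply (1) to $F=RS$. The theorem
shows that $z\mapsto\varphi(Rz)$ belongs to $H^\infty(\D)$. Since $R$ is arbitrary,
$\varphi$ is entire.
\end{proof}

\begin{remark}
Corollary \ref{C:operate} is an analogue of the theorem of Helson, Kahane,
Katznelson and Rudin \cite{HKKR} on functions which operate on Fourier--Stieltjes
transforms. For $d\le2$, by contrast, condition (1) holds for every $\varphi$.
\end{remark}

\begin{remark}
For $k=1$ the rectangles $R(v)$ have sides of length at most $r^{2r}$. So the
polynomial of Proposition \ref{P:scalar} has degree at most $2r^{2r}$, and
$\|S\|_\cA/\|S\|_\infty\ge\sqrt{r/2}$. Hence, for matrix polynomials of degree at
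most $N$ in four variables, the ratio of the two norms can be as large as a constant
times $(\log N/\log\log N)^{1/2}$. The upper bound of Hartz \cite{H} for scalar
polynomials in four variables is of order $(\log N)^2$.
\end{remark}

\section{The Herglotz--Agler class over the polyhalfplane}\label{S:HA}

In this section $S$ is the function constructed in the proof of Theorem
\ref{T:main}, and $s(w)=S(\frac{w-1}{w+1})$ for $w\in\Pi^d$.

\begin{theorem}\label{T:HA}
For a power series $\varphi$ with positive radius of convergence the following are
equivalent.
\begin{enumerate}
\item $\varphi(s)\in\HA(\Pi^d,\cL(\cU))$.
\item $\varphi(S)\in\HA(\D^d,\cL(\cU))$.
\item $\varphi$ converges on $\D$ and $\re\varphi\ge0$ there.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)$\Leftrightarrow$(2) is the Cayley change of variables.

(3)$\Rightarrow$(2): For a commuting tuple $T$ of strict contractions, each
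$S^{(k)}(T)$ is a nilpotent contraction. So $\re\varphi(S^{(k)}(T))\ge0$ by
Proposition \ref{P:classical}, and we take the direct sum over $k$.

(2)$\Rightarrow$(3): By Section \ref{S:eval}, $\re\varphi(S^{(k)}(T^{(k)}))\ge0$.
Theorem \ref{T:block}(4) gives $\re\varphi(J_k)\ge0$ for every $k$, and Proposition
\ref{P:classical} applies.
\end{proof}

We can now answer the second question.

\begin{corollary}\label{C:strict}
Let $d\ge4$ and $0<\varepsilon<1$. There is a function $f\in\HA(\Pi^d,\cL(\cU))$
with $\|f(w)-I\|\le\varepsilon$ for all $w\in\Pi^d$ such that, for every $c>0$,
neither $f-cI$ nor $cI-f$ belongs to $\HA(\Pi^d,\cL(\cU))$.
\end{corollary}

\begin{proof}
Choose $S$ with $\|S\|_\infty\le\varepsilon/3$, and let $f=(I+s)(I-s)^{-1}$. Then
$\|f(w)-I\|\le\frac{2\varepsilon/3}{1-\varepsilon/3}\le\varepsilon$. On $\D$ the
real part of $\frac{1+z}{1-z}$ is positive, with infimum $0$ and supremum
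$+\infty$. Apply Theorem \ref{T:HA}.
\end{proof}

By \cite[Theorem 6.3]{BK}, this $f$ has a long-resolvent realization by a
Herglotz--Agler operator pencil. Although $\re f\ge(1-\varepsilon)I$ at every point,
no function $f-cI$ with $c>0$ has such a realization. The next result shows that
inversion can even lead out of the linear span of all realizable functions.

\begin{proposition}
If $\varphi(s)$ is a finite linear combination of functions in
$\HA(\Pi^d,\cL(\cU))$, then the coefficients $\varphi_n$ are bounded. In particular,
the bounded function $(I-2s)^{-1}$ is not such a linear combination.
\end{proposition}

\begin{proof}
We work on the polydisk. Let $F\in\HA(\D^d,\cL(\cU))$ and $k\ge1$. Let $F^{(k)}$ be
the compression of $F$ to $\cU_k$, and put $Y=F^{(k)}(T^{(k)})$. Then $\re Y\ge0$.
Let $\xi_l$ be the vectors \eqref{E:xi}. The operator $(T^{(k)})^\alpha$ can link
$\delta_{\beta(u)}$ to $\delta_{\beta(v)}$ only if $\alpha=\beta(v)-\beta(u)$, which
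forces $u\subset v$. Hence $\langle Y\xi_k,\xi_0\rangle=0$. For the same reason,
$\langle Y\xi_l,\xi_l\rangle$ is the average of $\langle F(0)e_v,e_v\rangle$ over
$v\in\cP_l$. Positivity of $Y+Y^*$ on the span of $\xi_0$ and $\xi_k$ now gives
$$
|\langle Y\xi_0,\xi_k\rangle|\le2\|F(0)\|.
$$
The number $\langle Y\xi_0,\xi_k\rangle$ depends linearly on $F$. It is defined for
every holomorphic $F$, and for $F=\varphi(S)$ it equals $\varphi_k$ by Theorem
\ref{T:block}(4). The assertion follows.
\end{proof}

\section{Tuples satisfying von Neumann's inequality}\label{S:vN}

The polydisk is a spectral set for a tuple $T$ if $\|g(T)\|\le\|g\|_\infty$ for all
scalar polynomials $g$. We show that invisible spectrum already occurs among such
tuples.

\begin{theorem}\label{T:similar}
Let $d\ge4$ and $n\ge1$. There is a commuting $d$-tuple $T$ of contractions on a
separable Hilbert space with the following properties.
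\begin{enumerate}
\item $\|g(T)\|\le\|g\|_\infty$ for every polynomial $g$ with $n\times n$ matrix
coefficients.
\item For every $k\ge1$ there is a matrix polynomial $S^{(k)}$ with
$$
\|S^{(k)}\|_\cA\le1,\qquad\|S^{(k)}\|_\infty\le1/k,\qquad
\|S^{(k)}(T)^j\|\ge8^{-j}\quad(1\le j\le k).
$$
\item No tuple jointly similar to $T$ has a commuting unitary dilation.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $k$, put $r=9k^2$ and $t=1/8$, and use the notation of Section \ref{S:shifts}.
Let $G$ be the free group with one generator $g_{vu}$ for each pair $u\lessdot v$.
For $u\subset v$, let $g_{vu}$ be the product of the generators along the chain from
$u$ to $v$, in the order used for $W_{vu}$. This is a positive word of length
$|v|-|u|$, and different pairs $u\subsetneq v$ give different words. Apply
Proposition \ref{P:HT} with
$$
H=\{g_{vu}\colon u\subsetneq v\},\qquad N=n|X|,
$$
and take the weights $W_{vu}=\pi(g_{vu})$. Let $T$ and $S$ be given by \eqref{E:T}
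and \eqref{E:S}. We abbreviate $C_{g_{vu}}$ and $A_{g_{vu}}$ to $C_{vu}$ and
$A_{vu}$.

\smallskip
\textbf{Step 1: the norm of $S$.} Write
$\sum_{u\lessdot v}E_{vu}\otimes\lambda(g_{vu})=\mathbf C+\mathbf A$, where
$$
\mathbf C=\sum_{u\lessdot v}E_{vu}\otimes C_{vu},\qquad
\mathbf A=\sum_{u\lessdot v}E_{vu}\otimes A_{vu}.
$$
For different generators, the operators $C_g$ have orthogonal ranges, and so do the
operators $A_g^*$. Hence $\mathbf C^*\mathbf C\le rI$ and
$\mathbf A\mathbf A^*\le mI$. Since $|\cP|\le|X|$, Proposition \ref{P:HT} and Theorem
\ref{T:block}(3) give
$$
\|S\|_\infty\le\frac{\sqrt r+\sqrt m+1}{\sqrt{rm}}\le\frac3{\sqrt r}=\frac1k.
$$

\smallskip
\textbf{Step 2: a formula for real parts.} Let $f=\sum_\alpha f_\alpha\zeta^\alpha$
be an $n\times n$ matrix function which is holomorphic near $\overline\D{}^4$ and
satisfies $f+f^*\ge0$ on $\T^4$. Set $f_\alpha=0$ for $\alpha\notin\Z_+^4$. Let $L$
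be the Hilbert space obtained from the $\C^n$-valued trigonometric polynomials with
the semi-inner product $\int_{\T^4}\langle(f+f^*)p,q\rangle$, where the measure is
normalized. Then
\begin{equation}\label{E:moments}
\langle\zeta^\gamma a,\zeta^{\gamma'}b\rangle_L
=\langle(f_{\gamma'-\gamma}+f_{\gamma-\gamma'}^*)a,b\rangle,
\end{equation}
which vanishes if $\gamma$ and $\gamma'$ are incomparable. For $v\in\cP$, let
$L_v\subset L$ be the span of the vectors $\zeta^\gamma a$ with $\gamma\in X$,
$c(\gamma)=v$ and $a\in\C^n$. Then $\sum_v\dim L_v\le n|X|$. By \eqref{E:c} and
\eqref{E:moments},
\begin{equation}\label{E:orth}
L_u\perp L_v\qquad\text{if $u$ and $v$ are distinct cells of the same level.}
\end{equation}

Take a vector $x=\sum_{\gamma\in X}\delta_\gamma\otimes x_\gamma$ with
$x_\gamma\in\C^n\otimes\cE$, and put
$$
y_v=\sum_{c(\gamma)=v}\zeta^\gamma x_\gamma\in L_v\otimes\cE.
$$
By \eqref{E:T},
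$$
\langle f(T)x,x\rangle=\sum_{\gamma\le\gamma'}t^{|c(\gamma')|-|c(\gamma)|}
\big\langle(f_{\gamma'-\gamma}\otimes W_{c(\gamma')c(\gamma)})x_\gamma,
x_{\gamma'}\big\rangle.
$$
We group the terms according to $u=c(\gamma)$ and $v=c(\gamma')$. If $u=v$, twice the
real part of the group is $\|y_v\|^2$, by \eqref{E:moments}. If $u\subsetneq v$, then
\eqref{E:c} excludes $\gamma'\le\gamma$, so the second term in \eqref{E:moments} is
absent. The group then equals $t^{|v|-|u|}\langle(I\otimes W_{vu})y_u,y_v\rangle$.

For a unitary representation $\sigma$ of $G$ on a space $\cE_\sigma$ and
$1\le i\le k$, define an operator $Z_i(\sigma)$ on the external direct sum
$\bigoplus_vL_v\otimes\cE_\sigma$ by
$$
\langle Z_i(\sigma)y,y'\rangle=\sum_{u\subset v,\ |v|-|u|=i}
\langle(I\otimes\sigma(g_{vu}))y_u,y'_v\rangle_{L\otimes\cE_\sigma}.
$$
With $y=(y_v)$, we have shown that
\begin{equation}\label{E:real}
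2\re\langle f(T)x,x\rangle
=\|y\|^2+2\re\sum_{i=1}^kt^i\langle Z_i(\pi)y,y\rangle.
\end{equation}

\smallskip
\textbf{Step 3: the norm of $Z_i$.} By \eqref{E:split} and Proposition
\ref{P:cells}(2),
$$
\lambda(g_{vu})=\sum_{u\subset w\subset v}C_{vw}A_{wu}.
$$
Sorting the terms by $j=|w|-|u|$, we write $Z_i(\lambda)=\sum_{j=0}^iZ_{ij}$, where
$$
\langle Z_{ij}y,y'\rangle=\sum_w\Big\langle
\sum_{\substack{u\subset w\\|w|-|u|=j}}(I\otimes A_{wu})y_u,\
\sum_{\substack{v\supset w\\|v|-|w|=i-j}}(I\otimes C_{vw}^*)y'_v\Big\rangle.
$$
For fixed $w$, the terms of each inner sum are mutually orthogonal by \eqref{E:orth}.
The Cauchy--Schwarz inequality therefore gives
$$
|\langle Z_{ij}y,y'\rangle|^2\le
\Big(\sum_u\sum_w\|(I\otimes A_{wu})y_u\|^2\Big)
\Big(\sum_v\sum_w\|(I\otimes C_{vw}^*)y'_v\|^2\Big),
$$
with the same restrictions on the levels. For fixed $u$, the words $g_{wu}$ which
occur are distinct positive words of length $j$. For fixed $v$, the words $g_{vw}$
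are distinct positive words of length $i-j$. By \eqref{E:rowcol}, the right side is
at most $\|y\|^2\|y'\|^2$. Hence $\|Z_i(\lambda)\|\le i+1$.

Now $Z_i(\sigma)=\sum_{h\in H}a_h\otimes\sigma(h)$, with coefficients $a_h$ which do
not depend on $\sigma$. They act on $\bigoplus_vL_v$, whose dimension is at most $N$.
Each is either zero or has a single nonzero block, the orthogonal projection from
some $L_u$ to some $L_v$. So they are contractions, and Proposition \ref{P:HT} gives
$\|Z_i(\pi)\|\le i+2$.

\smallskip
\textbf{Step 4: von Neumann's inequality.} Since
$\sum_{i\ge1}(i+2)8^{-i}=\frac{22}{49}<\frac12$, formula \eqref{E:real} shows that
$\re f(T)\ge0$. Let $g$ be an $n\times n$ matrix polynomial with $\|g\|_\infty<1$,
and apply this to $f=(I+g)(I-g)^{-1}$. We obtain
$$
2\big(I-g(T)^*g(T)\big)=(I-g(T))^*\big(f(T)+f(T)^*\big)(I-g(T))\ge0.
$$
So $\|g(T)\|\le1$. By homogeneity, $T$ satisfies (1).

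\smallskip
\textbf{Step 5: conclusion.} Denote the tuple and the polynomial just constructed by
$T^{(k)}$ and $S^{(k)}$, and let $T=\bigoplus_kT^{(k)}$. Property (1) passes to direct
sums. Property (2) follows from Step 1 and Theorem \ref{T:block}(2) and (4).

Suppose that $VT_jV^{-1}$, $j=1,\dots,d$, had a commuting unitary dilation. Then
$\|g(T)\|\le\|V\|\,\|V^{-1}\|\,\|g\|_\infty$ for matrix polynomials $g$ of every size.
This is impossible, because $\|S^{(k)}(T)\|\ge1/8$ while $\|S^{(k)}\|_\infty\to0$.
Hence (3) holds.
\end{proof}

\begin{remark}
Part (1) shows that the tuples of this section, which detect the invisible spectrum
of operator-valued functions, detect nothing for matrix functions of a prescribed
size. So they cannot be used to decide whether the scalar algebra $\cA_d(\C)$ is
inverse-closed in $H^\infty(\D^d)$. We leave that question open, as well as the
validity of Theorems \ref{T:main} and \ref{T:similar} for $d=3$.
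\end{remark}

\begin{thebibliography}{99}

\bibitem{Ag} J.~Agler, \emph{On the representation of certain holomorphic functions
defined on a polydisc}, Oper. Theory Adv. Appl. \textbf{48}, Birkh\"auser, Basel,
1990, 47--66.

\bibitem{AM} J.~Agler and J.E.~McCarthy, \emph{Nevanlinna--Pick interpolation on the
bidisk}, J. Reine Angew. Math. \textbf{506} (1999), 191--204.

\bibitem{AHMR} A.~Aleman, M.~Hartz, J.E.~McCarthy, and S.~Richter, \emph{The Smirnov
class for spaces with the complete Pick property}, J. London Math. Soc. \textbf{96}
(2017), 228--242.

\bibitem{An} T.~And\^o, \emph{On a pair of commutative contractions}, Acta Sci. Math.
(Szeged) \textbf{24} (1963), 88--90.

\bibitem{BK} J.A.~Ball and D.S.~Kaliuzhnyi-Verbovetskyi, \emph{Schur--Agler and
Herglotz--Agler classes of functions: positive-kernel decompositions and
transfer-function realizations}, Adv. Math. \textbf{280} (2015), 121--187.

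\bibitem{BT} J.A.~Ball and T.T.~Trent, \emph{Unitary colligations, reproducing kernel
Hilbert spaces, and Nevanlinna--Pick interpolation in several variables}, J. Funct.
Anal. \textbf{157} (1998), 1--61.

\bibitem{BCSTT} A.~Basit, A.~Chernikov, S.~Starchenko, T.~Tao, and C.-M.~Tran,
\emph{Zarankiewicz's problem for semilinear hypergraphs}, Forum Math. Sigma
\textbf{9} (2021), e59.

\bibitem{Bu} A.~Buchholz, \emph{Norm of convolution by operator-valued functions on
free groups}, Proc. Amer. Math. Soc. \textbf{127} (1999), 1671--1682.

\bibitem{Ch} B.~Chazelle, \emph{Lower bounds for orthogonal range searching: I. The
reporting case}, J. ACM \textbf{37} (1990), 200--212.

\bibitem{FF} C.~Foias and A.E.~Frazho, \emph{The Commutant Lifting Approach to
Interpolation Problems}, Oper. Theory Adv. Appl. \textbf{44}, Birkh\"auser, Basel,
1990.

\bibitem{Ha} U.~Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has
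the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

\bibitem{HT} U.~Haagerup and S.~Thorbj{\o}rnsen, \emph{A new application of random
matrices: $\operatorname{Ext}(C^*_{\rm red}(F_2))$ is not a group}, Ann. of Math.
\textbf{162} (2005), 711--775.

\bibitem{H17} M.~Hartz, \emph{Von Neumann's inequality for commuting weighted
shifts}, Indiana Univ. Math. J. \textbf{66} (2017), 1065--1079.

\bibitem{H} M.~Hartz, \emph{On von Neumann's inequality on the polydisc},
arXiv:2311.14548.

\bibitem{HW} M.~Hartz and Y.~Wang, \emph{On the Schur--Agler norm},
arXiv:2602.14047.

\bibitem{HKKR} H.~Helson, J.-P.~Kahane, Y.~Katznelson, and W.~Rudin, \emph{The
functions which operate on Fourier transforms}, Acta Math. \textbf{102} (1959),
135--157.

\bibitem{Ni} N.~Nikolski, \emph{In search of the invisible spectrum}, Ann. Inst.
Fourier (Grenoble) \textbf{49} (1999), 1925--1998.

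\bibitem{Pa} S.~Parrott, \emph{Unitary dilations for commuting contractions}, Pacific
J. Math. \textbf{34} (1970), 481--490.

\bibitem{Pau} V.I.~Paulsen, \emph{Representations of function algebras, abstract
operator spaces, and Banach space geometry}, J. Funct. Anal. \textbf{109} (1992),
113--129.

\bibitem{Pi} G.~Pisier, \emph{A polynomially bounded operator on Hilbert space which
is not similar to a contraction}, J. Amer. Math. Soc. \textbf{10} (1997), 351--369.

\bibitem{Tr} S.R.~Treil, \emph{Angles between coinvariant subspaces and an
operator-valued corona problem. A question of Sz\H{o}kefalvi-Nagy}, Soviet Math.
Dokl. \textbf{38} (1989), 394--399.

\bibitem{Va} N.Th.~Varopoulos, \emph{On an inequality of von Neumann and an
application of the metric theory of tensor products to operators theory}, J. Funct.
Anal. \textbf{16} (1974), 83--100.

\bibitem{WP} N.~Wiener and H.R.~Pitt, \emph{On absolutely convergent
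Fourier--Stieltjes transforms}, Duke Math. J. \textbf{4} (1938), 420--436.

\end{thebibliography}
\end{document}
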